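# Triangular Slices of the Three Dimensional Ising Model Percolate Exactly at the Curie Point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that geometric spin clusters on a triangulated plane of a 3d Ising ferromagnet begin to percolate exactly at the Curie point. This holds for every summable, translation-invariant ferromagnetic pair interaction in $d\ge3$. It covers the (111) planes of the face-centered cubic lattice, and the coordinate planes of the simple cubic lattice with one diagonal added to each plaquette. Throughout the ordered phase, the minority clusters on the plane have exponential tails. The density of the infinite majority cluster grows at least like $(\beta-\beta_c)^{9/2}$. The main step shows that the two pure phases stay stochastically ordered when opposing fields act on the plane. For square-lattice slices the coincidence is false in general: we prove that it fails for 3d ferromagnets of long but finite range.

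---

The ordering of an Ising ferromagnet can be described by two kinds of clusters. Fortuin-Kasteleyn (FK) clusters percolate at the Curie point $\beta_c$ in every dimension. Geometric spin (GS) clusters, the connected sets of equal spins, do so in two dimensions [1]. The planar proof uses the fact that a circuit of spins screens its interior from its exterior. In three dimensions, GS clusters of both signs are found to percolate even somewhat below the Curie temperature [2].

Saberi and Dashti-Naserabadi [3] proposed that the coincidence is restored on a 2d slice. Their evidence came from simulations of the simple cubic (SC) and face-centered cubic (FCC) lattices; see also [4]. Recent simulations by Zhu *et al.* [5] refine this picture. On the square-lattice slice of the SC model they find the threshold $0.221708(8)$, slightly above $\beta_c\approx0.221655$. When a diagonal is added to each plaquette, they observe that self-matching makes the slice critical for $\beta\le\beta_c$. Self-matching does not show that this critical interval ends at $\beta_c$. For that, an arbitrarily small magnetization must force percolation in a single plane, where circuits screen nothing.

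This letter proves that it does, for all ferromagnetic pair interactions. We also prove that the statement cannot be extended to all square-lattice slices. To our knowledge, the threshold of a slice of a 3d model had not been determined rigorously before.

The closest rigorous results concern FK percolation in sufficiently thick slabs [6], and bulk spin percolation above the Curie temperature [7]. Our argument adapts the surface tension estimate of Lebowitz and Pfister [8] to a wetting problem of the type studied in [9]. It yields a strict form of stochastic domination, in the spirit of [10]. The final step combines non-coexistence [11] with sharpness [12], as was done for planar FK models in [12].

Consider spins $\sigma_x=\pm1$ on $\mathbb Z^d$, $d\ge3$, with couplings $J_{xy}=J_{x-y}=J_{y-x}\ge0$, $J_0=0$, and $\hat J=\sum_xJ_x<\infty$. We assume that the support of $J$ generates $\mathbb Z^d$. For a finite set $\Lambda$ and a field $g$, let $\mu^\pm_{\Lambda,g}$ be the measure with weight
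$$
\exp\Big(\beta\sum_{\{x,y\}\cap\Lambda\ne\emptyset}J_{xy}\sigma_x\sigma_y+\sum_{x\in\Lambda}g_x\sigma_x\Big),
$$
where all spins outside $\Lambda$ equal $\pm1$. Its expectation is $\langle\cdot\rangle^\pm_{\Lambda,g}$ and its partition function is $Z^\pm_{\Lambda,g}$. Let $m(\beta)$ be the magnetization of the infinite-volume plus state at zero field, and $\beta_c=\inf\{\beta:m(\beta)>0\}$.

The slice is $H=\mathbb Z^2\times\{0\}^{d-2}$. We fix $v\notin H$ with $J_v>0$. The square lattice $\mathbb S$ on $H$ has edge vectors $\pm e_1,\pm e_2$, and the triangular lattice $\mathbb T$ has in addition $\pm(e_1+e_2)$. Any Bravais lattice can be put in this form. For the FCC lattice with basis $(1,-1,0)$, $(0,1,-1)$, $(1,1,0)$, the graph $\mathbb T$ is the nearest-neighbor graph of a (111) plane.

Clusters and distances refer to $\mathbb T$ unless stated otherwise. In the plus state, let $\pi_n^\pm$ be the probability that a path of $\pm$ spins joins the origin to distance $n$, and let $\theta(\beta)=\lim_n\pi_n^+$.

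**Theorem 1.** *In the plus state the following hold.*

*(a) If $m(\beta)=0$, all clusters are almost surely finite, and $\pi_n^\pm\ge1/(2n+2)$.*

*(b) If $\beta>\beta_c$, there is almost surely exactly one infinite plus cluster, and $\pi_n^-$ decays exponentially in $n$.*

*(c) There is $c=c(J)>0$ with $\theta(\beta)\ge c(\beta-\beta_c)^{9/2}$ for $\beta_c<\beta\le\beta_c+1$. If $m(\beta_c)=0$, then $\theta(\beta)\to0$ as $\beta\downarrow\beta_c$.*

The percolation threshold is therefore $\beta_c$. For the nearest-neighbor SC model $m(\beta_c)=0$ [13], so the transition is continuous.

The main ingredient is the following theorem, in which $\preceq$ denotes stochastic domination.

**Theorem 2.** *Let $\beta>\beta_0>\beta_c$ and $m_0=m(\beta_0)$. Define $\lambda>0$ and $s\in(0,\frac12)$ by*
$$
\lambda=\tfrac12J_vm_0^2(\beta-\beta_0),\qquad \tanh s=\tanh\lambda\,\tanh\big(\tfrac12m_0\tanh\lambda\big).\tag{1}
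$$
*Then, at inverse temperature $\beta$ and for every finite $\Lambda$,*
$$
\mu^-_{\Lambda,\,s1_H}\preceq\mu^+_{\Lambda,\,-s1_H}.\tag{2}
$$

We use the following standard facts [14].

- *Griffiths' inequalities.* Suppose the couplings and fields of one model are bounded in absolute value by those of a ferromagnet with nonnegative fields. Then its correlations are bounded in absolute value by those of the ferromagnet.
- *FKG monotonicity.* The measures $\mu^\pm_{\Lambda,g}$ are positively associated and increase with $g$. As $\Lambda$ grows, $\mu^+_{\Lambda,g}$ decreases and $\mu^-_{\Lambda,g}$ increases.
- *Holley's criterion.* Let $P,P'$ be positive measures on a finite set of spins. Then $P'\preceq P$ if $P(+\text{ at }x\mid\zeta)\ge P'(+\text{ at }x\mid\zeta')$ for all $x$ and all configurations $\zeta\ge\zeta'$ of the other spins.

We first find which fields most reduce the influence of the boundary. For nonnegative fields the next lemma goes back to Lebowitz [15], whose duplicate variables we use. A complementary upper bound, for fields of arbitrary sign, is due to Ding, Song and Sun [16].

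**Lemma 1.** *In a finite ferromagnet with couplings $K_{xy}\ge0$, fix a field $b\ge0$ and set $I_x(g)=\langle\sigma_x\rangle_{g+b}-\langle\sigma_x\rangle_{g-b}$. If $|g|\le g'$ at every site, then $I_x(g)\ge I_x(g')$.*

*Proof.* Take independent samples $\sigma,\sigma'$ in the fields $g+b$ and $g-b$, and let $D$ be the set on which they differ. In the sum of the two energies, the bonds between $D$ and $D^c$ cancel and the other bonds are doubled. The remaining field is $2b$ on $D$ and $2g$ on $D^c$.

Write $W_S(h)$ and $[\,\cdot\,]_{S,h}$ for the partition function and expectation on $S$, with free boundary, couplings $2K$ and field $2h$. The law of $D$ is then $P_g(D)\propto W_D(b)W_{D^c}(g)$, and
$$
I_x(g)=2\sum_DP_g(D)\,1_{x\in D}\,[\sigma_x]_{D,b}.
$$
By Griffiths' inequalities, $1_{x\in D}[\sigma_x]_{D,b}$ increases with $D$. It therefore suffices to show $P_{g'}\preceq P_g$.

Fix a site $y$. For $S\not\ni y$ put
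$$
R_S(h)=\frac{W_{S\cup\{y\}}(h)}{W_S(h)}=2\Big[\cosh\Big(2h_y+2\sum_{z\in S}K_{yz}\sigma_z\Big)\Big]_{S,h}.
$$
Expand the hyperbolic cosine and apply Griffiths' inequalities to each monomial. This gives $R_S(h)\le R_{S'}(h')$ whenever $S\subset S'$ and $|h|\le h'$. Hence, for $y\notin D$, the ratio
$$
\frac{P_g(D\cup\{y\})}{P_g(D)}=\frac{R_D(b)}{R_{D^c\setminus\{y\}}(g)}
$$
increases with $D$, and it decreases when $g$ is replaced by $g'$. This is Holley's criterion. ∎

The boundary conditions $\pm$ act as fields $\pm b$ with $b_x=\beta\sum_{y\notin\Lambda}J_{xy}$. So Lemma 1 applies to
$$
I_x^\Lambda(g)=\langle\sigma_x\rangle^+_{\Lambda,g}-\langle\sigma_x\rangle^-_{\Lambda,g}\in[0,2],
$$
which also decreases as $\Lambda$ grows. We now show that no weak field on the slice can hide the boundary.

**Lemma 2.** *With the parameters of Theorem 2, $I_x^\Lambda(g)\ge m_0$ for every finite $\Lambda$, every $x\in\Lambda\cap H$ and every field with $|g|\le\lambda1_H$.*

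*Proof.* Let $A=\Lambda\cap H$. For $\beta'\in[\beta_0,\beta]$ and $h\ge0$, define
$$
\Phi(\beta',h)=\ln\big(Z^+_{\Lambda,h1_H}/Z^-_{\Lambda,h1_H}\big)
$$
at inverse temperature $\beta'$. Then $\Phi(\beta',0)=0$, and
$$
\partial_h\Phi=\sum_{x\in A}I_x^\Lambda(h1_H),\qquad
\partial_{\beta'}\Phi=\sum_{\{x,y\}\cap\Lambda\neq\emptyset}J_{xy}\big(\langle\sigma_x\sigma_y\rangle^+-\langle\sigma_x\sigma_y\rangle^-\big).
$$
Put $a_x=\langle\sigma_x\rangle^+$ and $u_x=\langle\sigma_x\rangle^-/a_x$. We have $a_x\ge m_0$ everywhere, and $u_x=-1$ outside $\Lambda$.

The total field of the plus system dominates that of the minus system in absolute value. Lebowitz's inequality [17] therefore gives
$$
\langle\sigma_x\sigma_y\rangle^+-\langle\sigma_x\sigma_y\rangle^-
\ge\big|\langle\sigma_x\rangle^+\langle\sigma_y\rangle^--\langle\sigma_x\rangle^-\langle\sigma_y\rangle^+\big|
\ge m_0^2|u_x-u_y|.\tag{3}
$$
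If one of the two sites lies outside $\Lambda$, the first inequality is an equality.

In $\partial_{\beta'}\Phi$, keep only the bonds on the rays $x,x+v,x+2v,\dots$ with $x\in A$, each stopped at its first site outside $\Lambda$. These rays are disjoint because $v\notin H$. The variation of $u$ along the ray from $x$ is at least
$$
1+u_x=2-I_x^\Lambda/a_x\ge2-I_x^\Lambda/m_0.
$$
Summing (3) along the rays gives
$$
\partial_{\beta'}\Phi+J_vm_0\,\partial_h\Phi\ge2J_vm_0^2|A|.\tag{4}
$$

Integrate (4) along the line $h=J_vm_0(\beta'-\beta_0)$, from $\beta_0$ to $\beta$. With $h_1=J_vm_0(\beta-\beta_0)$, this yields $\Phi(\beta,h_1)\ge2m_0h_1|A|$.

From now on the inverse temperature is $\beta$. By Lemma 1, $I_x^\Lambda(h1_H)$ decreases in $h$. Since $\lambda=m_0h_1/2$,
$$
2m_0h_1|A|\le\int_0^{h_1}\sum_{x\in A}I_x^\Lambda(h1_H)\,dh
\le m_0h_1|A|+h_1\sum_{x\in A}I_x^\Lambda(\lambda1_H).
$$
Thus the average of $I_x^\Lambda(\lambda1_H)$ over $A$ is at least $m_0$.

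Fix a finite $\Lambda_0\ni0$ and take $\Lambda=[-n,n]^d\cap\mathbb Z^d$. All but a vanishing fraction of the sites $x\in A$ satisfy $x+\Lambda_0\subset\Lambda$. For these sites, $I_x^\Lambda(\lambda1_H)\le I_0^{\Lambda_0}(\lambda1_H)$. Letting $n\to\infty$ gives $I_0^{\Lambda_0}(\lambda1_H)\ge m_0$. Translation invariance along $H$ and Lemma 1 finish the proof. ∎

To apply Holley's criterion to the slice directly, we would have to condition on its spins, which amounts to infinite fields. Lemma 2 covers only weak fields. We therefore apply the criterion to a noisy copy of the slice. Such two-layer systems are familiar from the study of non-Gibbsian measures [18].

*Proof of Theorem 2.* Attach an extra spin $\tau_x=\pm1$ to each $x\in A=\Lambda\cap H$. Define $Q^\pm_\rho$ by multiplying the weight of $\mu^\pm_{\Lambda,0}$ by
$$
\exp\sum_{x\in A}(\lambda\sigma_x\tau_x+\rho\tau_x).
$$
Let $r=\frac12m_0\tanh\lambda$. Summing over $\tau_x$ gives a factor proportional to $1+\sigma_x\tanh\lambda\tanh\rho$. By (1), the $\sigma$-marginals of $Q^-_r$ and $Q^+_{-r}$ are the two measures in (2).

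Under $Q^\pm_\rho$, condition on the extra spins at all sites of $A$ other than $x$. Then $\tau_x$ is a single spin in the field
$$
\rho+\operatorname{artanh}\big(\langle\sigma_x\rangle^\pm_{\Lambda,g(\tau)}\tanh\lambda\big),\tag{5}
$$
where $g(\tau)_y=\lambda\tau_y$ on $A\setminus\{x\}$ and $g(\tau)=0$ elsewhere. For $\tau\ge\tau'$, monotonicity and Lemma 2 give
$$
\langle\sigma_x\rangle^+_{\Lambda,g(\tau)}\ge\langle\sigma_x\rangle^+_{\Lambda,g(\tau')}\ge\langle\sigma_x\rangle^-_{\Lambda,g(\tau')}+m_0.
$$
The derivative of $\operatorname{artanh}$ is at least one. So the field (5) for $Q^+_{-r}$ at $\tau$ exceeds that for $Q^-_r$ at $\tau'$ by at least $m_0\tanh\lambda-2r=0$.

By Holley's criterion, the two sets of extra spins can be coupled with $\tau\ge\tau'$. Given them, the original spins have laws $\mu^+_{\Lambda,\lambda\tau}$ and $\mu^-_{\Lambda,\lambda\tau'}$, which are ordered in the same way. This proves (2). ∎

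We now pass to infinite volume. Let $\mu_h=\lim_\Lambda\mu^+_{\Lambda,h1_H}$ be the maximal Gibbs state with field $h$ on the slice. It is tail trivial, positively associated and invariant under translations along $H$ [14].

For $|h|\le2$, each spin takes each value with conditional probability at least
$$
\alpha=(1+e^{2\beta\hat J+4})^{-1},
$$
given all the others. By the Burton-Keane theorem [19], there is at most one infinite cluster of each sign.

Glazman, Harel and Zelesko [11, Theorem 1] proved the following. A site percolation on a locally finite planar graph that is tail trivial, positively associated and stochastically dominated by its complement has either no infinite cluster or infinitely many. Together with uniqueness, this gives:

(N) *If the law of $-\sigma$ under $\mu_h$ is dominated by $\mu_h$, then $\mu_h$ has no infinite minus cluster.*

Let $B_n$ be the ball of radius $n$ about the origin in $\mathbb T$. For a sign $\epsilon$, let $E_n^\epsilon(x)$ be the event that a path of spins $\epsilon$ joins $x$ to distance $n$ from $x$. Write $\pi_n^\epsilon(h)=\mu_h(E_n^\epsilon(0))$ and $\theta^\epsilon(h)=\lim_n\pi_n^\epsilon(h)$.

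**Lemma 3.** *Let $c_0=2\alpha^2/(1+24\alpha)$, $h\in[-1,0]$ and $t\in(0,1]$. If $\theta^\epsilon(h)<c_0t$, then $\pi_n^\epsilon(h-\epsilon t)$ decays exponentially in $n$.*

*Proof.* We follow Duminil-Copin, Raoufi and Tassion [12]. For $t\in[0,1]$ let
$$
\nu_{n,t}\propto\exp\Big(-\epsilon t\sum_{x\in B_{2n}}\sigma_x\Big)\mu_h,\qquad f_n(t)=\nu_{n,t}(E_n^\epsilon(0)),\qquad F_n=\sum_{j=0}^{n-1}f_j.
$$
The functions $f_n$ are smooth, and they decrease in $n$ and in $t$. They satisfy $f_n(0)=\pi_n^\epsilon(h)$ and $f_n(t)\ge\pi_n^\epsilon(h-\epsilon t)$. If $y\in B_n$ and $j\le n/2$, then $y+B_{2j}\subset B_{2n}$, so
$$
\nu_{n,t}(E_j^\epsilon(y))\le f_j(t).\tag{6}
$$

The law of the variables $\omega_x=1_{\sigma_x=\epsilon}$, $x\in B_n$, is monotonic: conditioning on larger values makes the other variables stochastically larger. Theorem 1.1 of [12] then states that, for an increasing event $E$ and any algorithm that determines it,
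$$
\operatorname{Var}(1_E)\le\sum_x\delta_x\operatorname{Cov}(1_E,\omega_x),
$$
where $\delta_x$ is the probability that $x$ is examined.

Take $E=E_n^\epsilon(0)$. Choose $k$ uniformly from $\{1,\dots,n\}$, examine the sphere of radius $k$, and explore its $\epsilon$-clusters inside $B_n$. This determines $E$. A site off the sphere is examined only if $E^\epsilon_{|k-|y||}(y)$ occurs for one of its at most six neighbors $y\in B_n$, where $|y|$ is the distance to the origin. By monotonicity in $j$ and (6),
$$
\sum_{k=1}^n\nu_{n,t}\big(E^\epsilon_{|k-|y||}(y)\big)\le4\sum_{0\le j\le n/2}\nu_{n,t}(E_j^\epsilon(y))\le4F_n.
$$
The average of $\delta_x$ over $k$ is thus at most $(1+24F_n)/n$.

We also have $-f_n'\ge2\sum_{x\in B_n}\operatorname{Cov}(1_E,\omega_x)$, $1-f_n\ge\alpha$ and $F_n\ge\alpha$. Combining these estimates,
$$
-f_n'\ge c_0\,\frac n{F_n}\,f_n.\tag{7}
$$
Lemma 3.1 of [12], in the variable $c_0(1-t)$, applies to any bounded convergent sequence of decreasing differentiable functions satisfying (7). It provides $t_1\in[0,1]$ such that $f_n(t)$ decays exponentially for $t>t_1$, and $\lim_nf_n(t)\ge c_0(t_1-t)$ for $t<t_1$. Hence $\theta^\epsilon(h)\ge c_0t_1$, and the hypothesis forces $t>t_1$. ∎

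*Proof of Theorem 1.* (a) If $m(\beta)=0$, the state $\mu_0$ is invariant under the spin flip. By (N), neither sign percolates. In the parallelogram $\{0,\dots,n\}^2$, either a plus path joins the left and right sides or a minus path joins the top and bottom. Each of these events has probability at most $(n+1)\pi_n^+=(n+1)\pi_n^-$, which gives the lower bound.

(b) Take $\beta_0=(\beta+\beta_c)/2$, and $s$ as in (1). Under $\mu_{-s}$, the law of $-\sigma$ is $\lim_\Lambda\mu^-_{\Lambda,s1_H}$. Theorem 2 and (N) give $\theta^-(-s)=0$. By Lemma 3, $\pi_n^-(h)$ decays exponentially for every $h\in(-s,0]$.

Fix such an $h$. If all plus clusters are finite, then every ball $B_k$ is surrounded by a minus circuit, because $\mathbb T$ is a triangulation. Such a circuit meets both halves of the first coordinate axis, so $E_j^-(je_1)$ occurs for some $j>k$. This has probability at most $\sum_{j>k}\pi_j^-(h)$, which tends to zero as $k\to\infty$. So an infinite plus cluster exists almost surely, and
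$$
\theta^+(h)>0\qquad(-s<h\le0).\tag{8}
$$
The case $h=0$ proves (b).

(c) By (8), $\pi_n^+(-s/2)$ does not tend to zero. Lemma 3 with $\epsilon=+$, $h=0$ and $t=s/2$ then gives $\theta(\beta)\ge c_0s/2$.

Write $\delta=\beta-\beta_c\le1$, and let $c$ denote positive constants depending only on $J$. The mean-field bound [20] gives $m_0\ge c\delta^{1/2}$. By (1), $\lambda\ge c\delta^2$ and
$$
s\ge cm_0\lambda^2\ge c\delta^{9/2}.
$$

Finally, $\theta(\beta)=\inf_{n,\Lambda}\mu^+_{\Lambda,0}(E_n^+(0))$ is an infimum of continuous functions of $\beta$, so it is upper semicontinuous. If $m(\beta_c)=0$, it vanishes at $\beta_c$ by (a), and it is therefore continuous there. ∎

We next examine how the result depends on the geometry of the slice. Since $\mathbb S\subset\mathbb T$, Theorem 1 has three consequences for square slices. Their threshold is at least $\beta_c$. Their minority clusters have exponential tails for all $\beta>\beta_c$. Their majority spins percolate for all $\beta>\beta_c$ if diagonal steps are allowed. Without diagonal steps, the last statement can fail.

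**Theorem 3.** *Let $\eta=\hat J^{-1}\sup_x\sum_{y\in H}J_{xy}$. If $\eta\le10^{-4}$ and $\beta\hat J\le1.001$, the plus state has no infinite cluster on $\mathbb S$. In particular, the threshold on $\mathbb S$ is strictly larger than $\beta_c$ for 3d Kac ferromagnets of sufficiently long finite range, and for the nearest-neighbor model in sufficiently high dimension.*

Here the Kac couplings are $J_x=\gamma^3\varphi(\gamma x)$ for $x\neq0$, with $\gamma$ small. The function $\varphi$ is a smooth, rotation-invariant, compactly supported probability density with $\varphi(0)>0$.

*Proof.* Freeze all spins of $H\setminus\{0\}$ to $+1$, and let $a_x$ be the resulting magnetizations in the plus state. At every unfrozen site, the mean-field inequality holds:
$$
\operatorname{artanh}a_x\le\beta\sum_yJ_{xy}a_y.\tag{9}
$$
To see this, work in finite volume and delete the site $x$. Put $\psi(t)=\ln\langle\exp(t\beta\sum_yJ_{xy}\sigma_y)\rangle$ in the remaining system. The left side of (9) equals $\frac12\int_0^1[\psi'(t)+\psi'(-t)]\,dt$. Apply Lemma 1 with $g=0$, $g'_y=t\beta J_{xy}$, and $b$ the field of the frozen and boundary spins. It bounds the integrand by $2\psi'(0)$. Griffiths' inequalities give $\psi'(0)\le\beta\sum_yJ_{xy}a_y$, and (9) passes to infinite volume.

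Let $a$ be the supremum of $a_x$ over the unfrozen sites. Then (9) gives
$$
a+a^3/3\le1.001\,(a+10^{-4}),
$$
which forces $a<0.1$. By monotonicity, a spin of $H$ is therefore plus with conditional probability less than $0.55$, whatever finite set of other spins of $H$ is given. So the plus spins are dominated by independent site percolation of density $0.55$. This is subcritical, since the site threshold of $\mathbb S$ exceeds $0.556$ [21]. The minus spins do not percolate, by Theorem 1 and (N).

For Kac couplings, $\eta=O(\gamma)$ and $\hat J\to1$ as $\gamma\to0$. Every $\beta>1$ lies in the ordered phase once $\gamma$ is small enough [22]. For the nearest-neighbor model, $\eta=2/d$, and the infrared bound [23] gives $\limsup_{d\to\infty}\beta_c\hat J\le1$. In both cases $\eta\le10^{-4}$ and $\beta_c\hat J<1.001$ eventually. ∎

Thus, on one plane of one 3d ferromagnet, the triangular threshold can equal $\beta_c$ while the square threshold exceeds it. The numerical estimates of [5] indicate the same behavior for the nearest-neighbor SC model.

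Two questions remain open. For the square slice of the nearest-neighbor SC model, we prove only that the threshold is at least $\beta_c$; Theorem 3 does not reach that model. We also obtain no result on the scaling limit of the interfaces, and so neither prove nor disprove the SLE$_5$ description proposed in [3].

We close with clusters built, like FK clusters, by keeping each bond between equal spins independently with probability $p$. Let $p_c(\beta)$ be the threshold of this model on $\mathbb T$. By Theorem 1(a), there is no percolation even at $p=1$ when $\beta<\beta_c$. The critical line leaves $p=1$ exactly at the Curie point.

**Corollary.** *For $\beta>\beta_c$, with $s$ as in the proof of Theorem 1, $p_c(\beta)\le(1+\alpha s)^{-1}<1$.*

*Proof.* Set $p=(1+\alpha s)^{-1}$. Starting from $\mu^+_{\Lambda,0}$, turn each plus spin of $A=\Lambda\cap H$ into a minus independently with probability $1-p$.

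Let $q(\zeta)$ be the $\mu^+_{\Lambda,0}$-probability that $\sigma_x=+1$, given the values $\zeta$ on $A\setminus\{x\}$. It increases with $\zeta$. The original spins lie above the thinned ones, so the corresponding conditional probability for the thinned spins is at least $p\,q(\zeta)$. In the field $-\frac s21_H$ it equals
$$
\frac{q(\zeta)}{q(\zeta)+(1-q(\zeta))e^s}\le p\,q(\zeta).
$$
By Holley's criterion and passage to the limit, the thinned slice dominates the slice of $\mu_{-s/2}$, which percolates by (8). Bond percolation with parameter $p$ percolates on any graph on which site percolation with parameter $p$ does [24]. Applying this to the graph of plus spins proves the claim. ∎

---

[1] A. Coniglio, C. R. Nappi, F. Peruggi and L. Russo, Commun. Math. Phys. **51**, 315 (1976).

[2] H. Müller-Krumbhaar, Phys. Lett. A **50**, 27 (1974).

[3] A. A. Saberi and H. Dashti-Naserabadi, arXiv:1012.1485 (2010).

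[4] J. J. Arenzon, L. F. Cugliandolo and M. Picco, arXiv:1412.7456 (2014).

[5] J. Zhu, T. Chen, Z. Li, S. Fang and Y. Deng, arXiv:2604.05772 (2026).

[6] T. Bodineau, Probab. Theory Relat. Fields **132**, 83 (2005); F. Severo, arXiv:2312.06831 (2023).

[7] J. Jiang and S. Lang, arXiv:2503.21147 (2025).

[8] J. L. Lebowitz and C.-E. Pfister, Phys. Rev. Lett. **46**, 1031 (1981).

[9] J. Fröhlich and C.-E. Pfister, Commun. Math. Phys. **112**, 51 (1987).

[10] E. I. Broman, O. Häggström and J. E. Steif, arXiv:math/0504532 (2005).

[11] A. Glazman, M. Harel and N. Zelesko, arXiv:2508.20917 (2025).

[12] H. Duminil-Copin, A. Raoufi and V. Tassion, Ann. Math. **189**, 75 (2019).

[13] M. Aizenman, H. Duminil-Copin and V. Sidoravicius, Commun. Math. Phys. **334**, 719 (2015).

[14] S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems* (Cambridge University Press, 2017); H.-O. Georgii, O. Häggström and C. Maes, arXiv:math/9905031 (1999).

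[15] J. L. Lebowitz, Commun. Math. Phys. **35**, 87 (1974).

[16] J. Ding, J. Song and R. Sun, arXiv:2107.09243 (2021).

[17] J. L. Lebowitz, J. Stat. Phys. **16**, 463 (1977).

[18] A. C. D. van Enter, R. Fernández, F. den Hollander and F. Redig, Commun. Math. Phys. **226**, 101 (2002).

[19] R. M. Burton and M. Keane, Commun. Math. Phys. **121**, 501 (1989).

[20] M. Aizenman, D. J. Barsky and R. Fernández, J. Stat. Phys. **47**, 343 (1987); H. Duminil-Copin and V. Tassion, Commun. Math. Phys. **343**, 725 (2016).

[21] J. van den Berg and A. Ermakov, Random Struct. Algorithms **8**, 199 (1996).

[22] M. Cassandro and E. Presutti, Markov Process. Relat. Fields **2**, 241 (1996); A. Bovier and M. Zahradník, J. Stat. Phys. **87**, 311 (1997).

[23] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. **50**, 79 (1976).

[24] G. Grimmett, *Percolation*, 2nd ed. (Springer, 1999), Section 1.6.
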